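# Real hyperbolic lattices that are not profinitely rigid

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $5\le n\le 9$ we construct finite-volume real hyperbolic $n$-manifolds whose fundamental groups are not determined by their finite quotients. Each of these groups $\Gamma$ contains infinitely many pairwise non-isomorphic finitely generated subgroups $H$ for which $\widehat H\to\widehat\Gamma$ is an isomorphism. This answers negatively the question of Jaikin-Zapirain and Lubotzky whether lattices in $\mathrm{SO}(n,1)$, $n\ge4$, are right Grothendieck rigid.

## 1. Introduction

Let $\Gamma$ be a finitely generated residually finite group. It is *profinitely rigid* if every finitely generated residually finite group with the same profinite completion is isomorphic to $\Gamma$. A finitely generated subgroup $H\le\Gamma$ is a *Grothendieck subgroup* if the inclusion induces an isomorphism $\widehat H\to\widehat\Gamma$. The group $\Gamma$ is *(right) Grothendieck rigid* if it has no proper Grothendieck subgroup.

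### Previous results

Lattices in $\mathrm{SO}(2,1)$ and $\mathrm{SO}(3,1)$ are subgroup separable, and hence Grothendieck rigid. Jaikin-Zapirain and Lubotzky [JL, §4] asked whether lattices in $\mathrm{SO}(n,1)$ are Grothendieck rigid for $n\ge4$. Sun [Su] showed that subgroup separability fails for $\mathrm{SO}(n,1;\mathbb Z)$ when $n\ge4$, but this does not decide the question.

Proper Grothendieck subgroups are known in reducible lattices, by Platonov–Tavgen' [PT] and Bass–Lubotzky [BL]. They are also known in groups produced by the Rips construction [BG, JL]. To our knowledge, none was known in a lattice of a simple Lie group.

As for profinite rigidity, Bridson, McReynolds, Reid and Spitler [BMRS] proved it for certain lattices in $\mathrm{PSL}_2(\mathbb C)$. Xu [Xu] recently proved that all lattices in $\mathrm{PSL}_2(\mathbb C)$ are distinguished from one another by their profinite completions; see also Hou [Ho].

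In the negative direction, Weiss Behar [WB] showed that higher rank arithmetic groups with the congruence subgroup property typically have finite-index subgroups that are not profinitely rigid. In rank one, Stover [St] answered a question of Reid by constructing non-rigid lattices in $\mathrm{PU}(n,1)$, using Galois conjugation of varieties. Neither construction applies to real hyperbolic lattices, and we know of no earlier non-rigid lattice in $\mathrm{SO}(n,1)$.

### New results

**Theorem A.** *Let $5\le n\le9$. There is a torsion-free finite-index subgroup $\Gamma_1\le\mathrm{SO}(n,1;\mathbb Z)$ with the following property. Every finite-index subgroup $\Gamma\le\Gamma_1$ contains infinitely many Grothendieck subgroups of infinite index that are pairwise non-isomorphic and not isomorphic to $\Gamma$. In particular, $\Gamma$ is neither Grothendieck rigid nor profinitely rigid.*

Put
$$D=\langle d_0,d_1,d_2\mid d_0^2,d_1^2,d_2^2\rangle,$$
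a virtually free group. Call an epimorphism $\psi:G\to D\times D$ **tame** if $\psi^{-1}(P)$ is finitely generated whenever $P\le D\times D$ is finitely generated and both projections of $P$ have finite index in $D$.

**Theorem B.** *For $5\le n\le9$, some lattice $\Lambda\le\mathrm{Isom}(\mathbb H^n)$ commensurable with $\mathrm{SO}(n,1;\mathbb Z)$ admits a tame epimorphism onto $D\times D$.*

**Corollary C.** *For every $n\ge5$, the group $\mathrm{SO}(n,1;\mathbb Z)$ has a finitely generated subgroup with undecidable membership problem.*

Our lattices are non-uniform, and we do not claim that the subgroups in Theorem A are finitely presented. We do not address cocompact lattices, the dimensions $n=4$ and $n\ge10$ in Theorem A, or rigidity within the class of lattices.

### Method

Our last step (§6) follows the scheme of [WB]. There one maps a lattice onto a product of independent local quotients, pulls back a subgroup of the product, and twists by an automorphism *at one place only*. The congruence subgroup property shows that the profinite completion is unchanged. Superrigidity shows that any isomorphism between the resulting groups is global, and this distinguishes them.

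Both tools fail for $\mathrm{SO}(n,1;\mathbb Z)$, but each ingredient has a counterpart here.

- The two places correspond to the two factors of $D\times D$ in Theorem B (§§2–4).
- The congruence subgroup property corresponds to an argument using computably inseparable sets (§5).
- Superrigidity is replaced by Grothendieck's extension theorem and Mostow–Prasad rigidity (§6).

The subgroups we pull back are fibre products, as in [PT]. The use of a quotient with $H_2=0$ comes from [BL, BG]. Proving finite generation by labelling reflections is in the spirit of [JNW], and our polyhedra are relatives of those in [PV].

## 2. A criterion for tameness

The indices $i,j$ range over $\mathbb Z/3$.

**Lemma 2.1.** *Let $A$ be generated by a finitely generated subgroup $T$ and six nonempty sets of involutions $R_i,B_j$, each a finite union of $T$-conjugacy classes. Let $\psi:A\to D\times D$ be a homomorphism with*
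$$\psi(T)=1,\qquad\psi(R_i)=\{(d_i,1)\},\qquad\psi(B_j)=\{(1,d_j)\}.$$
*Suppose that, for all $i,j$, the bipartite graph joining $r\in R_i$ to $b\in B_j$ when $rb=br$ is connected. Then $\psi$ is tame.*

*Proof.* Fix $r_i\in R_i$ and $b_j\in B_j$, and call these the red and blue letters. The groups $D_R=\langle r_0,r_1,r_2\rangle$ and $D_B=\langle b_0,b_1,b_2\rangle$ map isomorphically onto the two factors of $D\times D$.

Let $K\le\ker\psi$ be generated by $T$, all $rr_i$ with $r\in R_i$, and all $bb_j$ with $b\in B_j$. For $t\in T$ we have
$$r_itr_i=(r_i\cdot tr_it^{-1})\,t\in K,\qquad (trt^{-1})r_i=t\,(rr_i)\,(r_it^{-1}r_i),$$
and similarly for blue letters. So $K$ is generated by $T$, its six conjugates by the letters, and finitely many further elements. Thus $K$ is finitely generated.

Call a point $x$ of a right $A$-set *flat* if $K$ fixes it. This means that $T$ fixes $x$, that $xr=xr_i$ for all $i$ and $r\in R_i$ (the red conditions), and that $xb=xb_j$ for all $j$ and $b\in B_j$ (the blue conditions).

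**Step 1: completing squares.** Let $x$ be flat. If $r\in R_i$ and $b\in B_j$ commute, then
$$xr_ib=xrb=xbr=xb_jr.$$
By connectivity, all the points $xr_ib$ with $b\in B_j$ and $xb_jr$ with $r\in R_i$ coincide. Therefore $xr_ib_j=xb_jr_i$, the point $xr_i$ satisfies the blue conditions, and $xb_j$ satisfies the red conditions. The points $xr_i$ and $xb_j$ are fixed by $T$, because $r_iTr_i$ and $b_jTb_j$ lie in $K$.

Applying these observations also to $xr_i$ and $xb_j$ gives:

> If $x$, $xr_i$ and $xb_j$ are flat, then $xr_ib_j=xb_jr_i$ is flat.

Call a path labelled by red and blue letters flat if all its vertices are flat. The letters are involutions. So interchanging two consecutive letters of different colours in a flat path gives a flat path with the same endpoints.

**Step 2: generators.** Let $P$ be as in the definition of tameness. Choose words $w_1,\dots,w_k$ in the letters whose images generate $P$. Choose a finite set $U$ of red words representing the right cosets in $D$ of the first projection of $P$. Choose a finite set $V$ of blue words similarly for the second projection.

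Let $H$ be generated by the $w_l$ and the groups $uKu^{-1}$, where $u$ runs over all prefixes of words in $\{w_1,\dots,w_k\}\cup U\cup V$. Then $H$ is finitely generated and $\psi(H)=P$. It suffices to prove that $\ker\psi\le H$.

Let $X=H\backslash A$, with base point $x_0=H$. Each $w_l$ labels a flat loop at $x_0$, and each word of $U\cup V$ labels a flat path from $x_0$.

Let $a\in D_R$. There is a concatenation of the loops $w_l^{\pm1}$, followed by a word of $U$, whose red letters multiply to $a$. Moving the red letters to the front gives a flat red path from $x_0$ whose label represents $a$. Similarly, every $b\in D_B$ is represented by a flat blue path from $x_0$.

Joining these paths gives a flat path from $x_0a$ to $x_0b$ labelled $a^{-1}b$. Moving its blue letters to the front shows that $x_0ab$ is flat and that $x_0aba^{-1}=x_0b$. Hence
$$x_0D_RD_B=x_0D_BD_R$$
is a set of flat points invariant under $D_R$ and $D_B$. By flatness it is invariant under all the generators of $A$, so it equals $X$.

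Thus $K$ acts trivially on $X$, and the actions of $D_R$ and $D_B$ commute. The action of $A$ therefore factors through $\psi$, and $\ker\psi\le H$. ∎

**Lemma 2.2.** *Let $G=\langle A,\sigma\rangle$ with $\sigma^2=1$, and let $\psi:G\to D\times D$ be a homomorphism whose restriction to $A$ is tame. Suppose $\sigma$ centralizes a subgroup $C\le A$ whose image is $D\times1$ or $1\times D$. Then $\psi$ is tame.*

*Proof.* Let $E=\psi^{-1}(P)$, with $P$ as in the definition. Since $\psi|_A$ is onto, $G=EA$. The projections of $P$ have finite index, so $A=(E\cap A)UC$ for some finite $U\subset A$.

For $u\in U$ choose $e_u\in E$ with $u\sigma\in e_uA$. The group $E'=\langle E\cap A,\ e_u\ (u\in U)\rangle$ is finitely generated, and
$$E'A\sigma=E'UC\sigma=E'U\sigma C\subseteq E'A.$$
Hence $G=E'A$, and so $E=E'(E\cap A)=E'$. ∎

## 3. A labelling of the integer grid

Define $e,e':\mathbb Z^2\to\{0,1\}$ by the following congruences modulo $2$:
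$$e(s,t)\equiv\begin{cases}t+1&\text{if } s\equiv0\pmod 5,\\ t&\text{otherwise,}\end{cases}\qquad
e'(s,t)\equiv\begin{cases}t+1&\text{if } s\equiv2\pmod 5,\\ t&\text{otherwise.}\end{cases}$$
Put $c=s+e$ and $c'=s+e'$. On every unit square, each of $c,c'$ takes three consecutive integer values. Along an edge in the $t$-direction, both change by $\pm1$. From $(s,t)$ to $(s+1,t)$ the increments are as follows.

| $s \bmod 5$ | increment of $(c,c')$ |
|---|---|
| $0,4$ | $(2,1)$ or $(0,1)$, according to the parity of $t$ |
| $1,2$ | $(1,2)$ or $(1,0)$, according to the parity of $t$ |
| $3$ | $(1,1)$ |

In particular, along every edge at least one of $c,c'$ changes modulo $3$.

Now give $\mathbb Z^d$ coordinates $s,t,x_1,\dots,x_a,y_1,\dots,y_b$ with $a,b\ge1$, and possibly one further *idle* coordinate $\omega$. Define functions with values in $\mathbb Z/3$ by
$$f=\sum_l x_l-c(s,t),\qquad g=\sum_l y_l-c'(s,t).$$
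A point is *red* if its coordinate sum is even, and *blue* otherwise. Label red points by $f$ and blue points by $g$. Let $R_i$ be the set of red points with label $i$, and $B_j$ the set of blue points with label $j$. These sets are invariant under $30\mathbb Z^d$.

**Lemma 3.1.** *For all $i,j$, the subgraph of the grid $\mathbb Z^d$ induced on $R_i\cup B_j$ is connected.*

*Proof.* First let $d=4$, with coordinates $(s,t,x,y)$. Translating $x$ and $y$ by even integers, we may assume $i=j=0$.

For $z\in\mathbb Z^2$ and $m,m'\in\mathbb Z$, call
$$\nu(z;m,m')=(z,\ c(z)+3m,\ c'(z)+3m')$$
a *node*. Every node lies in $R_0\cup B_0$. Any other point of $R_0$ is adjacent to a node in the $y$-direction, and any other point of $B_0$ is adjacent to a node in the $x$-direction. It therefore suffices to connect the nodes.

Let $(z,p_1,p_2)$ and $(z',p_1',p_2')$ be nodes, with $z,z'$ adjacent and $\delta=p'-p\in\{0,\pm1\}^2$. We claim:

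> $(*)$ They are connected if the first is blue and $\delta_2\ne0$, or if the first is red and $\delta_1\ne0$.

In the first case, pass through $(z,p_1,p_2')\in R_0$ and then $(z',p_1,p_2')\in B_0$. The last point is equal or adjacent to the second node. The other case is symmetric. In particular, the nodes are always connected when $\delta=(\pm1,\pm1)$.

It follows that the component of $\nu((s,t);m,m')$ does not depend on $t$. Denote it by $[s;m,m']$. Using the increments $(2,1)$, $(1,2)$ and $(1,1)$ from the table, we obtain
$$[s;m,m']=\begin{cases}[s+1;m-1,m']&s\equiv0,4\pmod5,\\ [s+1;m,m'-1]&s\equiv1,2\pmod5,\\ [s+1;m,m']&s\equiv3\pmod5.\end{cases}\tag{1}$$
So every component has the form $[0;m,m']$, and $[0;m,m']=[5;m-2,m'-2]$.

Take $s\in\{0,5\}$ and $t=0$. The increment is $(0,1)$, and $\nu((s,0);m,m')$ is blue exactly when $s+m+m'$ is even. In that case $(*)$ and (1) give
$$[s;m,m']=[s+1;m,m']=[s;m+1,m'].$$
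The values $s=0$ and $s=5$ cover the two parities of $m+m'$. Hence $[0;m,m']$ is independent of $m$. By (1), so is every $[s;m,m']$.

Finally take $(s,t)=(2,0)$, where the increment is $(1,0)$. Given $m'$, choose $m$ so that $\nu((2,0);m,m')$ is red. Then
$$[2;m,m']=[3;m,m']=[2;m,m'+1].$$
Thus there is only one component.

For general $d$, slice the grid by fixing all coordinates except $s,t,x_1,y_1$. After a translation in $x_1,y_1$, each slice has the colouring and labelling just considered. Its part of the graph is therefore connected.

Suppose two slices differ by a unit vector $v$. Choosing first $y_1$ modulo $3$ and then $x_1$ modulo $6$, we find a red point $p$ in the first slice with $g(p+v)=j$ and $f(p)=i$. The edge from $p$ to $p+v$ joins the slices. ∎

Call a face of the standard cubulation of $\mathbb R^d$ *rich* if its red vertices carry all three labels, or its blue vertices do.

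**Lemma 3.2.** *A face is rich if its directions include one of the following:*

1. *$s$, $t$ and any third coordinate;*
2. *some $x_l$, some $y_m$, and a third coordinate other than $\omega$;*
3. *two $y$-coordinates and $\omega$.*

*Proof.* Suppose $f$ takes all three values on a square of the face, and the face has a further direction on which $f$ does not depend. Moving in that direction changes the colour, so the red vertices carry all three labels. The same holds for $g$ and the blue vertices.

In case 1, both functions take three values on an $(s,t)$-square, and at least one is independent of the third coordinate. In case 3, use $g$ and the direction $\omega$.

In case 2, at least one of $f,g$ changes along a given edge in the third direction. If $f$ changes, it takes three values on the square spanned by that edge and the direction $x_l$, and it is independent of $y_m$. The case of $g$ is symmetric. ∎

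## 4. The lattices

Put $d=n-1$ and use the upper half-space model of $\mathbb H^n$, with boundary $\mathbb R^d\cup\{\infty\}$. We define a family $\mathcal S$ of spheres in $\mathbb R^d$, invariant under $T=30\mathbb Z^d$. It always includes the *grid spheres*, which have centres in $\mathbb Z^d$ and squared radius $1/2$.

**The cases $4\le d\le7$.** Write $d=2k$ or $d=2k+1$, so $k\in\{2,3\}$. Order the coordinates as $(s,t,x_1,\dots,x_{d-3},y_1)$. Add the following spheres.

- *Large spheres*, of squared radius $(k-1)/2$, centred at the points of $(\mathbb Z+\frac12)^{2k}\times\mathbb Z^{d-2k}$. If $k=3$, use only the centres with even coordinate sum.
- For odd $d$, *small spheres* of squared radius $1/4$. Their centres are the points whose last coordinate and exactly two others lie in $\mathbb Z+\frac12$, the rest being integers.

**The case $d=8$.** Use coordinates $(s,t,x_1,x_2,y_1,y_2,y_3,\omega)$. View the extended Hamming code as a family of sets of coordinates, arranged to contain $J=\{y_1,y_2,y_3,\omega\}$. Its members are the empty set, the full set, $J$, the complement $J^c$, and twelve $4$-sets that meet $J$ in two elements.

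Take as centres all points of $\frac12\mathbb Z^8$ whose set of non-integral coordinates belongs to the code. These points form a copy of $E_8/\sqrt2$ [CS, Ch. 5]. Give every sphere squared radius $1/2$.

**Lemma 4.1.** *Two distinct spheres of $\mathcal S$ either bound disjoint open balls, or their exteriors meet at dihedral angle $\pi/2$ or $\pi/4$. The angle $\pi/4$ occurs only between a grid sphere and a large sphere, with $k=3$.*

*Proof.* For centres $p,p'$ and radii $r,r'$, put
$$N=|p-p'|^2-r^2-r'^2.$$
The open balls are disjoint if $N\ge2rr'$. If $0\le N<2rr'$, the cosine of the angle is $N/(2rr')$.

If $p-p'$ has $h$ non-integral coordinates, then $|p-p'|^2\in h/4+\mathbb Z_{\ge0}$. For the pairs grid–large, grid–small and large–small, $h$ equals $2k$, $3$ and $2k-1$ respectively, and in each case $h/4=r^2+r'^2$. Checking pairs of the same type as well gives the following table.

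| pair | $N$ lies in | $2rr'$ |
|---|---|---|
| small–small | $\frac12\mathbb Z_{\ge0}$ | $1/2$ |
| large–large, $k=3$ | $2\mathbb Z_{\ge0}$ | $2$ |
| grid–large, $k=3$ | $\mathbb Z_{\ge0}$ | $\sqrt2$ |
| all others, including $d=8$ | $\mathbb Z_{\ge0}$ | at most $1$ |

The lemma follows. ∎

The table also shows that $N/r^2$ is always an integer.

**Lemma 4.2.** *Modulo $T$, only finitely many points of $\mathbb R^d$ lie outside all the open balls bounded by spheres of $\mathcal S$.*

*Proof.* Normalize $E_8$ so that its roots have squared length $2$. Its covering radius is $1$, and its Voronoi cell is the polytope
$$\mathcal V=\{v:\langle v,\alpha\rangle\le1\text{ for all roots }\alpha\}$$
[CS, Chs. 4 and 21]. Any unit vector in $\mathcal V$ is therefore a vertex, so there are only finitely many. This proves the case $d=8$.

Let $d=7$, and let $\xi$ lie outside the open balls. Write $\xi=o+u$ with $o\in\mathbb Z^6\times(\mathbb Z+\frac12)$ and $u\in[-\frac12,\frac12]^7$. Put $\rho=|u|^2$. Relative to $o$, there are:

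- grid centres at $\pm\frac12\mathbf e_7$;
- small centres at $\frac12(\pm\mathbf e_l\pm\mathbf e_m)$, for $1\le l<m\le6$;
- large centres at $\frac12\varepsilon$, for all $\varepsilon\in\{\pm1\}^7$ in one parity class.

Being outside these balls means, respectively,
$$|u_7|\le\rho-\tfrac14,\qquad |u_l|+|u_m|\le\rho+\tfrac14,\qquad\langle\varepsilon,u\rangle\le\rho+\tfrac34.\tag{2}$$

Set $v=(\rho-\frac14,u)\in\mathbb R^8$, with coordinates numbered $0,\dots,7$. Then $|v|=\rho+\frac14$. Realize the roots of $E_8$ as the vectors $\pm\mathbf e_l\pm\mathbf e_m$ with $0\le l<m\le7$, together with $\pm\frac12(1,\varepsilon)$ for $\varepsilon$ in the above parity class. The roots with $\alpha_0\ge|\alpha_7|$ are
$$\mathbf e_0\pm\mathbf e_l\ \ (1\le l\le7),\qquad\pm\mathbf e_l\pm\mathbf e_m\ \ (1\le l<m\le6),\qquad\tfrac12(1,\varepsilon).$$
Each satisfies $\langle v,\alpha\rangle\le|v|$, by (2) and the bounds $|u_l|\le\frac12$.

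The region $\alpha_0\ge|\alpha_7|$ is a chamber for the reflections in the roots $\mathbf e_0\pm\mathbf e_7$, and it contains $v$ by (2). Moving a root into this chamber does not decrease its inner product with $v$. Hence $v/|v|\in\mathcal V$. The map $u\mapsto v/|v|$ is an inverse stereographic projection, so it is injective. This leaves finitely many possibilities for $u$.

The other cases are slices. In the family of open balls for $d=7$, setting the last coordinate to zero gives the family for $d=6$. Setting the fifth and sixth coordinates to zero instead gives the family for $d=5$. Setting the last coordinate of that family to zero gives the family for $d=4$. ∎

### Proof of Theorem B

**The lattice.** Let $Y\subset\mathbb H^n$ be the region above all the hemispheres bounded by $\mathcal S$. Each hemisphere contributes a facet: since $N\ge0$, its centre lies outside all the other closed balls. By Lemma 4.1, $Y$ is a locally finite Coxeter polyhedron.

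Poincaré's theorem [VS, Ch. 5, §1] says that the reflections in the facets generate a discrete group $W$ with fundamental domain $Y$. Its defining relations are $\sigma^2=1$, and $(\sigma\sigma')^m=1$ for facets meeting at angle $\pi/m$.

The translations in $T$ preserve $Y$. So $\Lambda=W\rtimes T$ is discrete, with fundamental domain $Y\cap([0,30]^d\times\mathbb R_{>0})$. This polyhedron has finitely many sides and, by Lemma 4.2, finitely many ideal points. It therefore has finite volume.

**Arithmeticity.** The quadratic form $\mathfrak q(u,a,b)=|u|^2-ab$ on $\mathbb Q^d\oplus\mathbb Q^2$ is rationally equivalent to the standard form of signature $(n,1)$. The sphere with centre $p$ and radius $r$ corresponds to the normal vector $v=(p,1,|p|^2-r^2)$. For two distinct spheres of $\mathcal S$,
$$\frac{2\langle v,v'\rangle_{\mathfrak q}}{\mathfrak q(v)}=-\frac{N}{r^2}\in\mathbb Z.$$
The vectors $v$ generate a full lattice in $(\frac14\mathbb Z)^{d+2}$. It is preserved by the reflections, and also by $T$, which permutes these vectors. Since $\Lambda$ has finite covolume, it is commensurable with $\mathrm{SO}(n,1;\mathbb Z)$.

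**The homomorphism for $d\le7$.** Identify each grid point with the reflection in its sphere. Define $\psi$ by
$$R_i\mapsto(d_i,1),\qquad B_j\mapsto(1,d_j),$$
and send $T$ and all the other generating reflections to $1$. Two grid spheres cross only when their centres are adjacent. They are then orthogonal and have opposite colours. So $\psi$ respects the relations of $W$. The labels are $T$-invariant, so $\psi$ is well defined on $\Lambda$.

By Lemmas 2.1 and 3.1, $\psi$ is tame on the subgroup generated by $T$ and the grid reflections.

Every other sphere is centred at the centre of a cubical face, and is orthogonal to the grid spheres at all vertices of that face. For a large sphere, the directions of the face include $s,t,x_1$. For a small sphere they are either $s,t,y_1$, or $y_1$, some $x_l$ and a third coordinate. In every case the face is rich by Lemma 3.2.

The reflection in such a sphere therefore centralizes a group of grid reflections mapping onto $D\times1$ or $1\times D$. There are finitely many $T$-orbits of spheres, so repeated application of Lemma 2.2 shows that $\psi$ is tame on $\Lambda$.

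**The homomorphism for $d=8$.** Call a centre $p$ *auxiliary* if its set of non-integral coordinates is $J$ and
$$x_1+x_2\equiv-c(s,t)\pmod3.$$
The function $f$ does not involve the coordinates in $J$, so it is defined at $p$, and $f(p)\equiv c(s,t)$. Define $\psi$ as before, except that the reflection at an auxiliary centre $p$ is sent to $(d_{f(p)},1)$.

Here the crossing spheres are exactly those with centres at distance $1$, and they are orthogonal. A grid point at distance $1$ from an auxiliary centre has the same value of $f$. Two auxiliary centres at distance $1$ differ in a single coordinate, which cannot be $x_1$ or $x_2$. They therefore have the same value of $c$ modulo $3$, and hence of $f$. Thus $\psi$ is again well defined.

As before, $\psi$ is tame on the subgroup generated by $T$ and the grid reflections. Every $4$-set in the code satisfies Lemma 3.2: $J$ falls under case 3, $J^c$ under case 1, and the others under case 1 or 2. So Lemma 2.2 allows us to adjoin all reflections whose centres have four non-integral coordinates, including the auxiliary ones.

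It remains to adjoin the reflection at a centre $p\in(\mathbb Z+\frac12)^8$. It commutes with the reflections at the sixteen centres obtained by changing each of $s,t,x_1,x_2$ by $\pm\frac12$. For each of the four resulting pairs $(s,t)$, the sum $x_1+x_2$ takes three consecutive values, so some choice is auxiliary. Since $c$ takes all three residues on a unit square, these auxiliary reflections generate a group mapping onto $D\times1$. Lemma 2.2 completes the proof. ∎

## 5. From finite generation to Grothendieck subgroups

The preimage of a Grothendieck subgroup could a priori have additional finite quotients. We exclude them using the following lemma, whose construction is essentially Miller's [M1].

**Lemma 5.1.** *There is a nontrivial finitely presented group $S$ such that every function $S\to\{0,1\}$ that is computable on words in the generators is constant.*

*Proof.* Choose disjoint computably enumerable sets $I_0,I_1\subset\mathbb N$ such that no computable set contains $I_0$ and misses $I_1$. The group
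$$\langle h,w_0,w_1,\dots\mid w_k=1\ (k\in I_0),\ \ w_k=h\ (k\in I_1)\rangle$$
is free, and $h\ne1$ in it. Apply the Higman–Neumann–Neumann two-generator embedding and then Higman's embedding theorem [Hi]. This embeds the group in a finitely presented group, in which a word for $w_k$ is computable from $k$.

The Adian–Rabin construction [M2, §3] embeds any finitely presented group with a given element $h\neq1$ in a finitely presented group normally generated by $h$. Let $S$ be the result.

Let $\chi:S\to\{0,1\}$ be computable, and let $x,y\in S$. The set
$$\{k:\chi(x\,yw_ky^{-1})=\chi(x)\}$$
is computable and contains $I_0$, so it meets $I_1$. Hence $\chi(x\,yhy^{-1})=\chi(x)$. The conjugates of $h$ generate $S$, so $\chi$ is constant. ∎

The lemma implies that $S$ has unsolvable word problem and no nontrivial finite quotient. In particular, $S$ is infinite and perfect. Let
$$1\to Z\to Q\to S\to1$$
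be its universal central extension. Then $H_1(Q)=H_2(Q)=0$, and $Q$ is finitely presented because $Z=H_2(S)$ is finitely generated. Any finite quotient of $Q$ equals the image of $Z$, so it is both abelian and perfect. Thus $Q$ has no proper subgroup of finite index.

Let $\Delta\le Q\times Q$ be the diagonal.

**Proposition 5.2.** *Let $\Gamma$ be a finitely generated group with solvable word problem, and let $\pi:\Gamma\to Q\times Q$ be onto. If $H=\pi^{-1}(\Delta)$ is finitely generated, then $\widehat H\to\widehat\Gamma$ is an isomorphism.*

*Proof.* Put $M=\ker\pi\le H$. No proper finite-index subgroup of $\Gamma$ contains $M$, so $\widehat H\to\widehat\Gamma$ is onto.

For injectivity, let $U\le H$ have finite index. We must find a finite-index subgroup $\Gamma'\le\Gamma$ with $\Gamma'\cap H\le U$. Since $H$ is finitely generated, we may assume that $U$ is characteristic in $H$. The group
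$$H^+=\pi^{-1}(\Delta\cdot(Z\times Z))$$
normalizes $H$, and hence normalizes $U$.

We claim that $M\cap U$ is normal in $\Gamma$. Fix $x\in M$, and put $\chi(\gamma)=1$ if $\gamma x\gamma^{-1}\in U$, and $\chi(\gamma)=0$ otherwise.

This function is computable on $\Gamma$. Indeed, $\gamma x\gamma^{-1}$ always belongs to $H$. So we can search for an expression for it in the generators of $H$, and then evaluate that expression in the finite group $H/U$.

The function $\chi$ is also constant on each coset $H^+\gamma$. If $(\bar\pi_1,\bar\pi_2):\Gamma\to S\times S$ is induced by $\pi$, then
$$H^+\gamma\longmapsto\bar\pi_1(\gamma)^{-1}\bar\pi_2(\gamma)$$
is a bijection $H^+\backslash\Gamma\to S$. Thus $\chi$ defines a function on $S$. That function is computable: replace each generator $a$ of $S$ by a fixed lift of $(1,a)$ to $\Gamma$. By Lemma 5.1, $\chi$ is constant, which proves the claim.

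Now put $\overline\Gamma=\Gamma/(M\cap U)$, and use bars for images in it. The subgroup $\overline M$ is finite and normal, with quotient $Q\times Q$. Its centralizer has finite index, so it maps onto $Q\times Q$, with central kernel. This central extension splits because $H_1(Q\times Q)=H_2(Q\times Q)=0$. Hence
$$\overline\Gamma=\overline M\times L,\qquad L\cong Q\times Q.$$
The group $L\cap\overline H\cong Q$ has no proper finite-index subgroup, so it lies in $\overline U$. The preimage of $L$ in $\Gamma$ is the required subgroup $\Gamma'$. ∎

## 6. Twisting one factor

We use two rigidity theorems.

- **Grothendieck** ([Gr]; see [JL, Theorem 1.1]). Let $H$ be a Grothendieck subgroup of $\Gamma$. Let $G$ be commensurable with $\mathbf G(\mathbb Z)$, where $\mathbf G$ is an affine group scheme of finite type over $\mathbb Z$. Then every homomorphism $H\to G$ extends uniquely to $\Gamma$.
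- **Mostow–Prasad** [Pr]. The fundamental group of a finite-volume hyperbolic manifold of dimension at least $3$ has finite outer automorphism group.

### Proof of Theorem A

Let $\psi=(\psi_1,\psi_2):\Lambda\to D\times D$ be as in Theorem B. Choose generators $q_1,\dots,q_m$ of $Q$. The group $D$ has a free subgroup of rank $2$ and index $2$. So it has a finite-index free subgroup $F$ with a basis $a_0,a_1,\dots,a_m$. By Selberg's lemma, choose a torsion-free finite-index subgroup
$$\Gamma_1\le\psi^{-1}(F\times F)\cap\mathrm{SO}(n,1;\mathbb Z).$$
Let $\Gamma\le\Gamma_1$ have finite index.

**The subgroups.** For $q\in Q$ define an epimorphism $\rho_q:F\to Q$ by $a_0\mapsto q$ and $a_l\mapsto q_l$ for $l\ge1$. In particular, $\rho_1$ kills $a_0$. Put
$$P_q=\{(u,v)\in F\times F:\rho_1(u)=\rho_q(v)\},\qquad H_q=\Gamma\cap\psi^{-1}(P_q).$$
The maps $\rho_q$ differ by automorphisms of $F$. So the groups $P_q$ are obtained from one another by twisting the second factor only.

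Both projections of $P_q$ equal $F$. The group $P_q$ is generated by lifts of a basis of the second factor, together with the elements $(1,r)$, where $r$ runs through a finite normal generating set of $\ker\rho_q$. By Theorem B, $\psi^{-1}(P_q)$ is finitely generated. So is its finite-index subgroup $H_q$.

The homomorphism $(\rho_1\psi_1,\rho_q\psi_2):\Gamma\to Q\times Q$ has image of finite index, so it is onto. The preimage of $\Delta$ is $H_q$. By Proposition 5.2, $H_q$ is a Grothendieck subgroup of $\Gamma$. Its index is infinite because $Q$ is infinite.

**There are infinitely many conjugacy classes.** Put $K=\Gamma\cap\ker\psi_1$. Then $F'=\psi_2(K)$ has finite index in $F$. The subgroup $H_q\cap K$ is normal in $\Gamma$, and its image under $\psi_2$ is $F'\cap\ker\rho_q$.

Suppose $H_q$ and $H_{q'}$ are conjugate in $\Gamma$. Then $H_q\cap K=H_{q'}\cap K$, so
$$F'\cap\ker\rho_q=F'\cap\ker\rho_{q'}.$$
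Hence $\rho_q(\ker\rho_{q'})$ is a finite normal subgroup of $Q$. It is central, because $Q$ has no proper finite-index subgroup. It contains $qq'^{-1}=\rho_q(a_0w^{-1})$, where $w$ is a word in $a_1,\dots,a_m$ representing $q'$.

Thus $q$ and $q'$ agree modulo the centre of $Q$. That centre is a proper subgroup, so it has infinite index. The $H_q$ therefore lie in infinitely many conjugacy classes.

**Every isomorphism is global.** Let $\theta:H\to H'$ be an isomorphism between Grothendieck subgroups of $\Gamma$. Since $\Gamma$ is arithmetic, Grothendieck's theorem extends $\theta$ and $\theta^{-1}$ to endomorphisms of $\Gamma$. By uniqueness, these endomorphisms are mutually inverse. So $\theta$ is the restriction of an automorphism of $\Gamma$.

Taking $H'=\Gamma$ shows that no $H_q$ is isomorphic to $\Gamma$. Since $\mathrm{Out}(\Gamma)$ is finite, each isomorphism class of Grothendieck subgroups contains only finitely many conjugacy classes. Hence the $H_q$ represent infinitely many isomorphism classes. ∎

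### Proof of Corollary C

It suffices to treat $n=5$. Following Mihailova [Mih], choose an epimorphism $\rho:F\to S$, and put
$$P=\{(u,v)\in F\times F:\rho(u)=\rho(v)\}.$$
As above, $E=\psi^{-1}(P)$ is finitely generated by Theorem B. A lift of $(1,w)$ belongs to $E$ exactly when $\rho(w)=1$. Since $S$ has unsolvable word problem, membership in $E$ is undecidable.

The subgroup $E\cap\mathrm{SO}(5,1;\mathbb Z)$ has finite index in $E$. It is therefore finitely generated, and an algorithm for membership in it would give one for $E$. ∎
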